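\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\oQ}{\overline{Q}}
\newcommand{\wG}{\widetilde{G}}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gl}{GL}
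\DeclareMathOperator{\Sl}{SL}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Integrability of quiver varieties]{Double quasi-Poisson pencils and the integrability of quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van den Bergh attached to any quiver a double Poisson bracket and a double quasi-Poisson bracket. They induce the symplectic structures of Nakajima's quiver varieties and of their multiplicative analogues. These two brackets span a pencil, and the gauged Casimir elements of the pencil form a commuting family of necklaces.

Our first main result is that this one family is a completely integrable system on every additive and every multiplicative quiver variety. The quiver, the dimension vector, the parameters and the symplectic leaf are arbitrary, and all the fibres are Lagrangian. The proof rests on the fact that $K_2$ of a field is generated by symbols.

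Our second main result is that the components of a general fibre are open subsets of commutative algebraic groups, on which the flows are linear. As an application, Goldman's bracket on the $\Gl_N$-character variety of any closed or punctured surface admits a complete set of commuting trace functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In the noncommutative Poisson geometry of Van den Bergh \cite{VdB1}, one identity in an associative algebra $\cA$ gives an identity on the representation spaces of $\cA$ in all dimensions. Fairon and Valeri \cite{FV} developed cohomology theories for this geometry, including quasi-Poisson and gauged versions (the latter after \cite{AKKN}). The application that they put forward is to find integrable systems on the moduli spaces of representations, by looking for $2$-cocycles that span a pencil with the given bracket.

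This programme meets two difficulties. One needs a pencil, and one needs to prove that it yields \emph{enough} Hamiltonians. The second point depends on the dimension vector, and the spaces of interest are very degenerate symplectic leaves. In this paper we resolve both difficulties for all quivers, which provide the main examples of the theory.

\subsection*{The additive case}
Let $Q$ be a quiver with double $\oQ$. The path algebra $\C\oQ$ has a constant double Poisson bracket with moment map $\sum_{a\in Q}[a,a^*]$, and Hamiltonian reduction produces the quiver varieties of Nakajima \cite{Na}. Their resemblance to moduli spaces of Higgs bundles has long raised the question whether they all carry integrable systems; see \cite{FR,RS}.

The answer is known for quivers of particular shapes. Framed Jordan and cyclic quivers give Calogero--Moser systems \cite{Wi,CS,FG}. Star-shaped quivers give Garnier--Gaudin systems \cite{Be,FR}, and comet-shaped quivers are studied in \cite{RS}. If the general representation of $Q$ in the given dimension is simple, one may use the traces of the cycles of $Q$. Nekrasov's Hitchin systems on nodal curves \cite{Ne} are also closely related. We are not aware of a theorem covering all quivers and dimension vectors.

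\subsection*{The multiplicative case}
There is also a double quasi-Poisson bracket on $\C\oQ$, with moment map $\prod_{a\in\oQ}(1+aa^*)^{\pm1}$. It leads to the multiplicative quiver varieties of Crawley-Boevey and Shaw \cite{CBS,Y}, which contain the character varieties of surfaces as open subsets. Integrable systems of Ruijsenaars--Schneider type were constructed on them for framed Jordan and cyclic quivers \cite{CF1,CF2,F}.

For character varieties of rank $2$, the traces along a pants decomposition are complete \cite{Go,JW}. In higher rank they are too few, and they give superintegrable systems \cite{AR}. Alekseev \cite{Al} obtained commuting Hamiltonians on moduli spaces of flat connections from a transfer matrix of XXZ type. His construction is the closest precursor of the Hamiltonians used here.

\subsection*{Relating the two cases}
The double quasi-Poisson bracket is the sum of the constant bracket $P_0$ and of a quadratic term $P_\infty$. By rescaling the arrows, one sees that each $P_0+zP_\infty$ is quasi-Poisson. Its moment map at the vertex $s$ is
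\[
\Phi_s(z)=\prod_{a\in\oQ,\ t(a)=s}(e_s+z\,aa^*)^{\pm1}.
\]
The usual bi-Hamiltonian argument shows that the functions
\[
\tr\Phi_s(z)^k,\qquad \tr(aa^*)^k
\]
commute for all the brackets in the pencil.

Our first main result (Theorem \ref{Thm:Main1}) is that \emph{these functions are complete on every additive and every multiplicative quiver variety}. All their common level sets are Lagrangian, so a smooth quiver variety of dimension $2r$ has a flat Lagrangian fibration over $\C^r$. Completeness also holds on each symplectic leaf of the singular affine quiver varieties (Corollary \ref{Cor:Sing}).

Our second main result (Theorem \ref{Thm:Main2}) is that these systems are algebraically integrable: the flows linearize on commutative algebraic groups. Unlike Hitchin's fibration, ours is not proper. Both results apply to $\Gl_N$-character varieties, in any genus and with any conjugacy classes at the punctures (Corollary \ref{Cor:Char}).

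The main point is completeness. It is usually proved by computing the genus of a spectral curve, or by Bolsinov's rank criterion \cite{Bo}. Here the spectral curves may be reducible and non-reduced on a whole leaf, and we compute no dimension at all. Instead, we restrict the symplectic forms of all the members of the pencil to a level set. At each vertex this gives a $2$-form which depends on $z$. It comes from $K_2$ of a function field, so it is logarithmic. We deduce that it has no pole in $z$, and then that it vanishes.

Several ideas are borrowed. The matrices $\Phi_s(z)$ are monodromy matrices of classical spin chains, cf.\ \cite{HM}. Forms depending on a spectral parameter are used by Krichever and Phong \cite{KP}, and proving isotropy by reduction to a Borel subgroup is inspired by Ginzburg \cite{Gi}. The description of Goldman's form by a group cocycle can be found in \cite{We}, and its relation to $K_2$ in \cite{FoG}. The linearization adapts the classical method of \cite{RSTS,Be}.

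\section*{Outline of the paper}

In Section \ref{Sec:Setup}, we fix the notation and collect the known facts on quiver varieties that we need.
In Section \ref{Sec:Pencil}, we introduce the pencil and its Hamiltonians, and we state the two main theorems.
In Section \ref{Sec:Log}, we prove a vanishing theorem for isospectral products of matrices and deduce Theorem \ref{Thm:Main1}.
In Section \ref{Sec:Lin}, we prove Theorem \ref{Thm:Main2}.
In Section \ref{Sec:Appl}, we treat singular quiver varieties, necklace Lie algebras and character varieties.

\section{Set up and preliminary results}\label{Sec:Setup}

We work over $\C$. A subvariety of a smooth symplectic variety of dimension $2r$ is \emph{Lagrangian} if it has pure dimension $r$ and the symplectic form vanishes on its smooth locus. Fibres carry their reduced structure.

\subsection{Double brackets from quivers}
Let $(Q,S,h,t)$ be a finite quiver with vertex set $S$. Loops and multiple arrows are allowed. The double $\oQ$ has an involution $a\mapsto a^*$, and we put $\epsilon(a)=1$, $\epsilon(a^*)=-1$ for $a\in Q$. We fix a total order on $\oQ$. In the path algebra $\cA=\C\oQ$ we have $a=e_{t(a)}ae_{h(a)}$.

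We use the notation of \cite{FV}. Thus $\cA_\sharp=\cA/[\cA,\cA]$, and $(\mathbb T^*\cA)_\sharp$ is the space of noncommutative multivector fields modulo graded commutators, with its bracket $\{-,-\}_{\mathrm{SN}}$. The gauge elements are $\Delta_s:b\mapsto be_s\otimes e_s-e_s\otimes e_sb$. The double derivation $\partial_a$ sends $a$ to $e_{t(a)}\otimes e_{h(a)}$ and the other arrows to $0$. With $F_a=\partial_{a^*}a^*-a\partial_a$, we put
\begin{equation}\label{Eq:P}
P_0=\frac12\sum_{a\in\oQ}\epsilon(a)\,\partial_a\partial_{a^*},\qquad
P_\infty=\frac12\sum_{a\in\oQ}\epsilon(a)\,a^*a\,\partial_a\partial_{a^*}-\frac12\sum_{a<b}F_aF_b,
\end{equation}
and $P_\tau=P_0+\tau P_\infty$ for $\tau\in\C$. Then $P_0$ and $P_1$ are Van den Bergh's double Poisson and double quasi-Poisson structures \cite[\S6]{VdB1}. We also introduce the following elements of $\cA[[z]]$:
\begin{gather*}
A_a=aa^*,\qquad g_a(z)=e_{t(a)}+zA_a,\qquad \gamma_a(z)=g_a(z)^{\epsilon(a)}=e_{t(a)}+zM_a(z),\\
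\Phi_s(z)=\prod_{t(a)=s}\gamma_a(z)=e_s+z\mu_s(z).
\end{gather*}
Inverses are taken in $e_{t(a)}\cA[[z]] e_{t(a)}$, and the product follows the order of $\oQ$. Note that $M_a(0)=\epsilon(a)A_a$, and that $\sum_s\mu_s(0)=\sum_{a\in Q}[a,a^*]$.

\subsection{Representation spaces}
Fix a nonzero dimension vector $\bn=(n_s)$. Let $X$ be the space of tuples of matrices, of size $n_{t(a)}\times n_{h(a)}$ for $a\in\oQ$. We use the same letter for an element of $\cA$ and for the corresponding matrix function on $X$. The group $\wG=\prod_{a\in\oQ}\Gl_{n_{t(a)}}$ acts on $X$ by
\[
a\mapsto u_a\,a\,u_{a^*}^{-1},\qquad\text{so that}\quad A_a\mapsto u_aA_au_a^{-1}.
\]
The group $G=\prod_s\Gl_{n_s}$ acts through the diagonal map to $\wG$. We write $\xi_X$ for the vector field which generates the action of $\exp(\varepsilon\xi)$.

Let $\pi_\tau=\tr(P_\tau)$ be the bivector induced on $X$. Let $X_\tau\subset X$ be the open subset where all the $g_a(\tau)$ are invertible. On it we have the equivariant map $\mu(\tau)=(\mu_s(\tau))_s$ with values in $\Lie G$.

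For invertible matrix functions $g,g'$ we set
\begin{equation}\label{Eq:cocycle}
(g\,|\,g')=\tr\big(g^{-1}dg\wedge dg'\,g'^{-1}\big).
\end{equation}
Define $2$-forms on $X_\tau$ by
\begin{align}
\widetilde\omega_\tau&=\frac12\sum_{a\in\oQ}\epsilon(a)\tr\big(g_a(\tau)^{-1}da\wedge da^*\big),\nonumber\\
\omega_\tau&=\widetilde\omega_\tau+\frac1{2\tau}\sum_{a\in\oQ}\Big(\prod_{b<a,\ t(b)=t(a)}\gamma_b(\tau)\,\Big|\,\gamma_a(\tau)\Big).\label{Eq:omega}
\end{align}
Here and below, an expression with $\tau$ in the denominator is read at $\tau=0$ as a limit. The last sum is divisible by $\tau^2$, so $\omega_0=\widetilde\omega_0=\sum_{a\in Q}\tr(da\wedge da^*)$. A direct computation using $g_aa=ag_{a^*}$ gives, for $\xi=(\xi_a)\in\Lie\wG$,
\begin{equation}\label{Eq:moment}
\widetilde\omega_\tau(\xi_X,-)=\frac1{2\tau}\sum_{a\in\oQ}\tr\Big(\xi_a\big(\gamma_a^{-1}d\gamma_a+d\gamma_a\,\gamma_a^{-1}\big)\Big),\qquad\gamma_a=\gamma_a(\tau).
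\end{equation}

Consider an adjoint orbit of $\Gl_N$, consisting of matrices $M$ for which $g=1+\tau M$ is invertible. It carries the $2$-form
\begin{equation}\label{Eq:sigma}
\sigma_\tau([\xi,M],[\eta,M])=\frac1{2\tau}\tr\big(\xi g^{-1}\eta g-\eta g^{-1}\xi g\big).
\end{equation}
For $\tau=0$ this is the Kirillov--Kostant--Souriau form $\tr(M[\xi,\eta])$. If $M$ is a map with values in one orbit, we write $\sigma_\tau(M)$ for the pull-back of $\sigma_\tau$. Evaluating \eqref{Eq:moment} on $\eta_X$, we get
\begin{equation}\label{Eq:orbit}
\widetilde\omega_\tau=\sum_{a\in\oQ}\sigma_\tau(M_a(\tau))\qquad\text{on each $\wG$-orbit in $X_\tau$.}
\end{equation}

\subsection{Quiver varieties}
Let $\theta\in\Z^S$ satisfy $\theta\cdot\bn=0$. Let $X_\tau^\theta\subset X_\tau$ be the open set of $\theta$-stable representations, i.e.\ those for which $\theta\cdot\dim V'>0$ for every proper nonzero subrepresentation $V'$ \cite{Ki}. It is a principal $G/\C^\times$-bundle over a smooth variety. For an adjoint orbit $\OO\subset\Lie G$, put
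\[
\cM_\tau^\theta(\bn,\OO)=\big(X_\tau^\theta\cap\mu(\tau)^{-1}(\OO)\big)/G.
\]
Suppose that $\OO=\{\lambda\}$ with $\lambda\in\C^S$. For $\tau=0$ we get the stable locus of a quiver variety. For $\tau=1$ we get the stable locus of the multiplicative quiver variety with parameter $q=1+\lambda$. Framings are included by adding a vertex of dimension $1$ \cite{CB}. In that case, the stable locus is the whole quiver variety for generic $\theta$.

The next statement gathers known results.

\begin{proposition}[\cite{AKSM,AMM,VdB1,VdB2,Y}]\label{Pr:Known}
For each $\tau\in\C$, the bivector $\pi_\tau$ defines a Poisson bracket on $G$-invariant functions. Furthermore:
\begin{enumerate}
\item The Hamiltonian vector field of $\tr\Phi_s(\tau)^k$ on $X_\tau$ is tangent to the $G$-orbits.
\item There is a polynomial $p$, depending only on $a,k,\tau$, such that the Hamiltonian vector field of $\tr A_a^k$ at $x$ is $\xi_X(x)$, where $\xi_a=p(A_a(x))$ and $\xi_b=0$ for $b\neq a$.
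\item The varieties $\cM_\tau^\theta(\bn,\OO)$ are smooth, and their connected components are the symplectic leaves of $X_\tau^\theta/G$. Up to an overall sign, their symplectic form pulls back to
\begin{equation}\label{Eq:red}
\omega_\tau-\sum_{s\in S}\sigma_\tau(\mu_s(\tau))\qquad\text{on }X_\tau^\theta\cap\mu(\tau)^{-1}(\OO).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
For $\tau=0$ this is ordinary Hamiltonian reduction. For $\tau\neq0$, multiplying all arrows by $\sqrt\tau$ pulls $(\pi_1,\omega_1,\Phi(1))$ back to $(\tau^{-1}\pi_\tau,\tau\omega_\tau,\Phi(\tau))$. So let $\tau=1$.

By \cite[\S\S6--7]{VdB1} and \cite[\S8]{VdB2}, $X_1$ is a non-degenerate Hamiltonian quasi-Poisson $\wG$-space with moment map $(\gamma_a(1))_a$ and $2$-form $\pm\widetilde\omega_1$. The bivector $\pi_1$ is obtained from it by fusion. By \cite[\S10]{AKSM}, the $2$-form which corresponds to $\pi_1$ is the fused form $\pm\omega_1$; see also \cite{Y,BCS}.

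Item (1) follows from the moment map condition for $G$. Item (2) follows from the one for $\wG$, because the fusion terms are built from the vector fields $\xi_X$, and these kill $\tr A_a^k$.

Item (3) is quasi-Hamiltonian reduction \cite[\S\S4--5]{AMM}. Indeed, the stabilizers on $X_1^\theta$ are the scalars, so $\mu(1)$ has constant rank $\dim G-1$ there. The Hamiltonian vector field $v_f$ of a local invariant function $f$ preserves $\mu(1)$ and satisfies $\omega_1(v_f,-)=\pm df$. Hence the $v_f$ span $\ker d\mu(1)$. Finally, \eqref{Eq:red} is $G$-basic and agrees with $\omega_1$ on this kernel.
\end{proof}

\section{A pencil of double quasi-Poisson brackets}\label{Sec:Pencil}

\subsection{The pencil and its Hamiltonians}
Give weight $1$ to the arrows and weight $-1$ to the $\partial_a$. Then $P_0$ has weight $-2$, while $P_\infty$ and $\Delta_s$ have weight $0$. Separating the weights in Van den Bergh's identity $\{P_1,P_1\}_{\mathrm{SN}}=\frac16\sum_s\Delta_s^3$ gives
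\[
\{P_0,P_\infty\}_{\mathrm{SN}}=0,\qquad \{P_\tau,P_\tau\}_{\mathrm{SN}}=\frac{\tau^2}{6}\sum_{s\in S}\Delta_s^3 .
\]
So $P_\infty$ is a $2$-cocycle in the double Poisson complex of $P_0$. It is not Poisson in general, but it is gauged Poisson in the sense of \cite[Ch.~5]{FV}. We thus have a pencil in the gauged complex. It induces a pencil of Lie brackets $\{-,-\}_\tau$ on $\cA_\sharp$, with
\begin{equation}\label{Eq:trace}
\pi_\tau(d\tr f,d\tr f')=\tr\{f,f'\}_\tau,\qquad f,f'\in\cA_\sharp .
\end{equation}

\begin{definition}
We let $\cH\subset\cA_\sharp$ be the span of the $A_a^k$ and of the Taylor coefficients of the $\Phi_s(z)^k$, for $a\in\oQ$, $s\in S$ and $k\geq0$.
\end{definition}

The space $\cH$ depends neither on $\bn$ nor on $\tau$. For fixed $\bn$, put
\[
\delta_a(z)=\det g_a(z),\qquad
\chi_s(z,y)=\det\big(y-\Phi_s(z)\big)\prod_{t(a)=s,\ \epsilon(a)=-1}\delta_a(z).
\]
The minors of $g^{-1}$ become polynomial in $g$ after multiplication by $\det g$. By the Cauchy--Binet formula, $\chi_s$ is therefore a polynomial in $z,y$ with coefficients in $\C[X]^G$.

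We denote by $\HH$ the morphism from $X$ to an affine space whose components are the coefficients of all the $\delta_a$ and $\chi_s$. By Newton's identities, these components generate the same algebra as $\tr(\cH)$.

\begin{proposition}\label{Pr:Comm}
For every $\tau\in\C$, the components of $\HH$ commute for $\pi_\tau$, and $\{\cH,\cH\}_\tau=0$.
\end{proposition}

\begin{proof}
The vector field in Proposition \ref{Pr:Known}(2) kills all the matrices $A_b$. So $\tr A_a^k$ commutes with every component of $\HH$.

Let $z\neq w$ be nonzero complex numbers. By Proposition \ref{Pr:Known}(1), the invariant functions $\tr\Phi_s(z)^k$ and $\tr\Phi_{s'}(w)^l$ commute on $X_z\cap X_w$ both for $\pi_z$ and for $\pi_w$. Each $\pi_\tau$ is a linear combination of $\pi_z$ and $\pi_w$, so they commute for $\pi_\tau$. Their bracket is rational in $z$ and $w$, hence their Taylor coefficients commute too.

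The last claim follows from \eqref{Eq:trace}, since an element of $\cA_\sharp$ whose trace vanishes for all $\bn$ is zero \cite[\S11.1]{CBEG}.
\end{proof}

\subsection{Main statements}
In both theorems, $Q$, $\bn$, $\tau$, $\theta$ and $\OO$ are arbitrary. We let $L$ be a connected component of $\cM_\tau^\theta(\bn,\OO)$, of dimension $2r$.

\begin{theorem}\label{Thm:Main1}
The components of $\HH$ form a completely integrable system on $L$. More precisely, $\HH(L)$ has dimension $r$, and every nonempty fibre of $\HH|_L$ is Lagrangian. There are $r$ linear combinations of the components of $\HH$ which define a flat morphism $L\to\C^r$ with Lagrangian fibres.
\end{theorem}

\begin{theorem}\label{Thm:Main2}
Let $c$ be a general point of $\HH(L)$. Each connected component of the fibre of $\HH|_L$ over $c$ is isomorphic to a Zariski open subset of a connected commutative algebraic group. Under this isomorphism, the Hamiltonian vector fields of the components of $\HH$ are translation invariant.
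\end{theorem}

\section{Logarithmic forms and isospectral families}\label{Sec:Log}

\subsection{Preparation}\label{ss:Prep}
Let $F_0\subset F$ be fields of characteristic zero, and let $d:F\to\Omega^1_{F/F_0}$ be the differential. We call $g\in\Gl_N(F)$ \emph{admissible} if its characteristic polynomial splits over $F_0$.

Formula \eqref{Eq:cocycle} defines a $2$-cocycle of $\Gl_N(F)$ with values in the trivial module $\Omega^2_{F/F_0}$. This means that
\[
(g\,|\,g')+(gg'\,|\,g'')=(g'\,|\,g'')+(g\,|\,g'g''),
\]
which follows from the Leibniz rule. Put $\langle u;b\rangle=(u\,|\,b)-(ubu^{-1}\,|\,u)$. Let $b'=vbv^{-1}$. The cocycle identities for the triples $(u,v,b)$, $(u,b',v)$ and $(ub'u^{-1},u,v)$ give
\begin{equation}\label{Eq:add}
\langle uv;b\rangle=\langle u;vbv^{-1}\rangle+\langle v;b\rangle .
\end{equation}

\begin{lemma}\label{Lem:varpi}
Let $g$ be admissible, and write $g=ubu^{-1}$ with $u,b\in\Gl_N(F)$ and $b$ upper triangular. Then $\varpi(g):=\langle u;b\rangle$ depends only on $g$.
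\end{lemma}

\begin{proof}
By \eqref{Eq:add}, it suffices to prove that $\langle v;b\rangle=0$ when $b$ and $b'=vbv^{-1}$ are both upper triangular and admissible. By the Bruhat decomposition, $v=v_1nv_2$ with $v_1,v_2$ upper triangular and $n$ a permutation matrix. Then
\[
\langle v;b\rangle=\langle v_1;v_1^{-1}b'v_1\rangle+\langle n;v_2bv_2^{-1}\rangle+\langle v_2;b\rangle .
\]
The middle term vanishes because $dn=0$. In the other two terms both entries are upper triangular, and the second entry has its diagonal in $F_0$. So each trace involves the product of an upper triangular and a strictly upper triangular matrix of $1$-forms, and it vanishes.
\end{proof}

By the Jordan normal form, we can always choose $b\in\Gl_N(F_0)$. With $\vartheta=du\,u^{-1}$ we then have $g^{-1}dg=g^{-1}\vartheta g-\vartheta$, so that
\begin{equation}\label{Eq:varpiJ}
\varpi(g)=-(g\,|\,u)=\tr\big(\vartheta\wedge g^{-1}\vartheta g\big).
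\end{equation}

Suppose that $\gamma_1,\dots,\gamma_m$ and their product $\gamma_0=\gamma_1\cdots\gamma_m$ are admissible. We define
\begin{equation}\label{Eq:W}
W(\gamma_1,\dots,\gamma_m)=\sum_{i=1}^m\varpi(\gamma_i)+\sum_{i=2}^m(\gamma_1\cdots\gamma_{i-1}\,|\,\gamma_i)-\varpi(\gamma_0).
\end{equation}
A $2$-form is called \emph{logarithmic} if it is a $\Z$-linear combination of forms $\frac{df}{f}\wedge\frac{df'}{f'}$ with $f,f'\in F^\times$.

We use the following classical facts about the stable group $\Sl(F)$ \cite[\S\S5,\,8,\,9]{Mi}. The group $H_2(\Sl(F),\Z)$ is $K_2(F)$, and it is generated by the Steinberg symbols. In the bar complex, the symbol $\{f,f'\}$ is represented up to sign by the cycle $[D|D']-[D'|D]$, where $D=\diag(f,f^{-1},1)$ and $D'=\diag(f',1,f'^{-1})$.

\begin{proposition}\label{Pr:Log}
The form $W(\gamma_1,\dots,\gamma_m)$ is logarithmic.
\end{proposition}

\begin{proof}
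For $0\leq i\leq m$, write $\gamma_i=u_ib_iu_i^{-1}$ with $b_i\in\Gl_N(F_0)$ upper triangular. In the bar complex of $\Gl_N(F)$, where $\partial[g|g']=[g]+[g']-[gg']$, consider the chains
\[
\beta_i=[u_i|b_i]-[\gamma_i|u_i],\qquad
\beta=\sum_{i=1}^m\beta_i+\sum_{i=2}^m[\gamma_1\cdots\gamma_{i-1}|\gamma_i]-\beta_0 .
\]
The form $W$ is the value of the cocycle on $\beta$. Since $\partial\beta_i=[b_i]-[\gamma_i]$, we have $\partial\beta=\sum_{i=1}^m[b_i]-[b_0]$.

Now $\prod_{i=1}^m\det b_i=\det b_0$, and the determinant identifies $H_1(\Gl_N(F_0),\Z)$ with $F_0^\times$. So $\partial\beta=\partial\beta'$ for a chain $\beta'$ of $\Gl_N(F_0)$. The cocycle vanishes on $\beta'$. Hence $W$ is its value on the \emph{cycle} $\beta-\beta'$.

Consider the homomorphism $j:\Gl_N(F)\to\Sl(F)$, $j(g)=\diag(g,\det g^{-1})$. The difference $(j(g)\,|\,j(g'))-(g\,|\,g')$ is logarithmic. It therefore suffices to show that the cocycle takes logarithmic values on $H_2(\Sl(F),\Z)$. On the generators recalled above, its value is
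\[
(D\,|\,D')-(D'\,|\,D)=2\,\frac{df}f\wedge\frac{df'}{f'}.\qedhere
\]
\end{proof}

\subsection{The vanishing theorem}
Let $K$ be a finitely generated extension of $\C$. A matrix $M\in\gl_N(K)$ with eigenvalues in $\C$ is a $K$-point of a complex adjoint orbit. So $\sigma_\tau(M)\in\Omega^2_{K/\C}$ is defined when $1+\tau M$ is invertible.

\begin{theorem}\label{Thm:Van}
Let $A_1,\dots,A_m\in\gl_N(K)$ and $\epsilon_1,\dots,\epsilon_m\in\{\pm1\}$. Put
\[
\gamma_i(z)=(1+zA_i)^{\epsilon_i}=1+zM_i(z),\qquad \Phi(z)=\gamma_1(z)\cdots\gamma_m(z)=1+z\mu(z).
\]
Assume that the characteristic polynomial of each $A_i$ has coefficients in $\C$, and that the one of $\Phi(z)$ has coefficients in $\C(z)$. Then, for any $\tau\in\C$ such that all the $1+\tau A_i$ are invertible, we have in $\Omega^2_{K/\C}$
\begin{equation}\label{Eq:Van}
\sum_{i=1}^m\sigma_\tau(M_i(\tau))+\frac1{2\tau}\sum_{i=2}^m\big(\gamma_1(\tau)\cdots\gamma_{i-1}(\tau)\,\big|\,\gamma_i(\tau)\big)-\sigma_\tau(\mu(\tau))=0 .
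\end{equation}
\end{theorem}

\begin{proof}
Let $F_0$ be a finite extension of $\C(z)$ over which the characteristic polynomial of $\Phi(z)$ splits. It is the function field of a smooth connected projective complex curve $C$. Let $F$ be the function field of $C_K=C\times_\C\Spec K$. Then
\[
\Omega^k_{F/F_0}=F\otimes_K\Omega^k_{K/\C}.
\]
The $\gamma_i(z)$ and their product are admissible. So \eqref{Eq:W} defines a form $W$, which we view as a rational function on $C_K$ with values in the $K$-vector space $\Omega^2_{K/\C}$.

Let $p$ be a closed point of $C_K$, with local ring $\cO_p$. The derivation $d$ is $1\otimes d_K$ on the structure sheaf, so it maps $\cO_p$ to $\cO_p\otimes_K\Omega^1_{K/\C}$. There are two kinds of points.
\begin{itemize}
\item If $p$ lies over a closed point of $C$, we call it \emph{fixed}. Its residue field is $K$, and $\cO_p$ has a uniformizer in $F_0$. Evaluation at $p$ commutes with $d$.
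\item If $p$ lies over the generic point of $C$, we call it \emph{moving}. Then $F_0\subset\cO_p$.
\end{itemize}
We shall also use the following remark:
\begin{equation}\label{Eq:tri}
\parbox{0.82\textwidth}{a matrix over $\cO_p$ with eigenvalues in $F_0$ is conjugate under $\Gl_N(\cO_p)$ to an upper triangular matrix.}
\end{equation}
To see it, intersect a stable complete flag of $F^N$ with $\cO_p^N$. Since $\cO_p$ is a discrete valuation ring, this gives a stable flag of direct summands.

\medskip
\underline{Step i:} $W$ is constant on $C_K$.

Let $p$ be fixed. Any $f\in F^\times$ is the product of an element of $F_0^\times$ and of a unit of $\cO_p$, so $df/f$ is regular at $p$. By Proposition \ref{Pr:Log}, $W$ is regular at $p$. This covers the points above $z=\infty$, and those where some $1+zA_i$ is singular.

Let $p$ be moving. The matrix $1+zA_i$ has entries in $\cO_p$ and determinant in $F_0^\times\subset\cO_p^\times$. So the $\gamma_i(z)$ and $\Phi(z)$ belong to $\Gl_N(\cO_p)$. By Lemma \ref{Lem:varpi} we may compute $\varpi$ using \eqref{Eq:tri}. Then every term of \eqref{Eq:W} is regular at $p$.

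Thus $W$ has no pole. As $H^0(C_K,\cO)=K$, it is constant.

\medskip
\underline{Step ii:} Let $p$ be a fixed point with $z(p)=\tau\in\C$. Let $M\in\gl_N(\cO_p)$ have eigenvalues in $F_0$, and assume that $g=1+zM$ belongs to $\Gl_N(\cO_p)$. Then $\varpi(g)/2z$ is regular at $p$, with value $\sigma_\tau(M(p))$.

Write $M=uTu^{-1}$ as in \eqref{Eq:tri}. Since $dz=0$,
\[
\frac{\varpi(g)}{z}=\tr\big(u^{-1}du\wedge dT\,(1+zT)^{-1}\big)-\tr\big(g^{-1}dM\wedge du\,u^{-1}\big).
\]
This is regular at $p$, and its value depends only on $u(p)$ and $T(p)$. The diagonal entries of $T(p)$ are complex numbers. We can thus replace $M$ by $M(p)\in\gl_N(K)$ without changing the value.

By Lemma \ref{Lem:varpi}, we may then take $u\in\Gl_N(K)$ and $T\in\gl_N(\C)$. Comparing \eqref{Eq:varpiJ} with \eqref{Eq:sigma} gives $\varpi(g)/2z=\sigma_z(M)$ as rational functions of $z$. The claim follows.

\medskip
\underline{Step iii:} Conclusion.

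Let $\tau$ be as in the statement, and let $p$ be a fixed point with $z(p)=\tau$. Apply Step ii to the $M_i(z)$ and to $\mu(z)$. The terms in the middle sum of \eqref{Eq:W} belong to $z^2\cO_p\otimes\Omega^2_{K/\C}$. So $W/2z$ is regular at $p$, and its value is the left-hand side of \eqref{Eq:Van}.

The value $\tau=0$ is always allowed, and it shows that $W$ vanishes at the points above $z=0$. By Step i we get $W=0$, which proves \eqref{Eq:Van} for every $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main1}}
Let $Y$ be an irreducible component of a fibre of $\HH|_L$. Its preimage $Z\subset X_\tau^\theta$ is irreducible. Put $K=\C(Z)$, and regard the arrows as matrices over $K$. Since $\HH$ is constant on $Z$, the polynomials $\delta_a$ and $\chi_s$ have complex coefficients.

We first show that a dense open subset of $Z$ lies in a single $\wG$-orbit. For $a\in Q$, view $(a,a^*)$ as a representation over $K$ of the oriented cycle with two vertices. (We use two vertices even if $a$ is a loop.) By Fitting's lemma, it is the direct sum of a nilpotent part and of a part on which both maps are invertible. The nilpotent part is a sum of uniserial representations, which are given by matrices with entries $0$ and $1$. On the invertible part we can choose bases in which $a=1$ and $a^*$ is in Jordan form. Its eigenvalues lie in $\C$ because $\delta_a\in\C[z]$. So the generic point of $Z$ is conjugate under $\wG(K)$ to a complex point, as claimed.

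By \eqref{Eq:orbit}, $\widetilde\omega_\tau$ restricts to $\sum_a\sigma_\tau(M_a(\tau))$ in $\Omega^2_{K/\C}$. We insert this in \eqref{Eq:omega} and group the arrows according to their tails. The restriction of the form \eqref{Eq:red} becomes the sum over $s\in S$ of the left-hand sides of \eqref{Eq:Van}, taken for the matrices $A_a$ with $t(a)=s$. It vanishes by Theorem \ref{Thm:Van}. Since $Z\to Y$ is smooth and surjective, Proposition \ref{Pr:Known}(3) shows that $Y$ is isotropic. In particular $\dim Y\leq r$.

By Proposition \ref{Pr:Comm}, the differentials of the components of $\HH$ span an isotropic subspace of each cotangent space of $L$. So $\dim\HH(L)\leq r$, and
\[
\dim Y\geq 2r-\dim\HH(L)\geq r.
\]
Therefore $\dim Y=\dim\HH(L)=r$.

Finally, Noether normalization gives a linear projection to $\C^r$ which is finite on the closure of $\HH(L)$. The fibres of the resulting map $L\to\C^r$ are finite unions of fibres of $\HH|_L$, so they are Lagrangian. A morphism between smooth varieties whose fibres have the expected dimension is flat.
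\qed

\section{Linearization of the flows}\label{Sec:Lin}

Fix $c\in\HH(X)$ and put $X_{[c]}=\HH^{-1}(c)$. We construct a local action of a commutative algebraic group on $X_{[c]}$. No assumption is made on the spectral curves.

\subsection{The group}
Fix a vertex $s$ with $N=n_s>0$. Let $a_1<\dots<a_m$ be the arrows of $\oQ$ with tail $s$. We assume $m\geq1$; the other vertices play no role. We abbreviate $\gamma_i=\gamma_{a_i}$, and similarly $g_i$, $A_i$. The matrices
\[
\Phi^{(i)}=\gamma_{i+1}\cdots\gamma_m\,\gamma_1\cdots\gamma_i,\qquad i\in\Z/m,
\]
satisfy $\Phi^{(0)}=\Phi_s$ and $\gamma_i\Phi^{(i)}=\Phi^{(i-1)}\gamma_i$.

Put $\delta=\prod_i\delta_{a_i}$. Each $\delta\Phi^{(i)}$ is polynomial in $z$, of degree at most $\ell=m(N+1)$, and its characteristic polynomial depends only on $c$. This polynomial defines a spectral curve $\rho:\Sigma\to\PP^1$ in the total space of $\cO(\ell)$, which may be non-reduced. We have
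\[
\cR:=\rho_*\cO_\Sigma=\bigoplus_{j=0}^{N-1}\cO(-j\ell),\qquad H^0(\Sigma,\cO_\Sigma)=\C .
\]

Let $x\in X_{[c]}$. By the Cayley--Hamilton theorem, $\delta\Phi^{(i)}$ turns $\cO_{\PP^1}^N$ into an $\cR$-module $E_i$. The matrix $g_i(z)$ is an $\cR$-linear map
\[
g_i:E_{i'}\to E_{i''}(1),\qquad
(i',i'')=\begin{cases}(i,i-1)&\text{if }\epsilon(a_i)=1,\\ (i-1,i)&\text{if }\epsilon(a_i)=-1,\end{cases}
\]
where the twist allows a simple pole at $z=\infty$. In the coordinate $\zeta=1/z$ we have $g_i=z(\zeta+A_i)$. Hence
\begin{equation}\label{Eq:coker}
\operatorname{coker}g_i=\C^N[\zeta]/(\zeta+A_i)=\C^N,\qquad\text{where $\zeta$ acts as $-A_i$.}
\end{equation}

Let $D\subset\PP^1$ be the sum of the point $z=0$ and of the divisors $\det(\zeta+A_i)=0$. It depends only on $c$. Let $J_s$ be the identity component of the Picard scheme of line bundles on $\Sigma$ with a trivialization along $\rho^{-1}(D)$. It is a connected commutative algebraic group, and it carries a universal line bundle \cite[Ch.~8]{BLR}.

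For $\xi$ in an open neighbourhood of the identity of $J_s$, all the $E_i\otimes_\cR\xi$ are trivial vector bundles on $\PP^1$. The trivialization of $\xi$ identifies their fibres at $z=0$ with $\C^N$. This identifies the bundles themselves with $\cO^N_{\PP^1}$. The map $g_i\otimes1$ then takes the form $1+zA_i^\xi$.

The cokernel of $g_i$ is a sheaf on $\rho^{-1}(D)$, where $\xi$ is trivialized. It is therefore identified with the cokernel of $g_i\otimes1$. By \eqref{Eq:coker}, this identification is a matrix $u_{a_i}(x,\xi)\in\Gl_N$, regular in $\xi$, such that
\[
A_i^\xi=u_{a_i}(x,\xi)\,A_i\,u_{a_i}(x,\xi)^{-1}.
\]

For $a\in\oQ$, let $T_a$ be the group of units of $\C[\zeta]/(\det(\zeta+A_a))$. The group
\[
J=\prod_sJ_s\times\prod_{a\in\oQ}T_a
\]
is connected and commutative, and it depends only on $c$. On an open neighbourhood $U_x\subset J$ of the identity, we use the action of $\wG$ to define
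\[
\psi_x:U_x\to X,\qquad \psi_x\big((\xi_s),(p_a)\big)=\big(u_a(x,\xi_{t(a)})\,p_a(-A_a)\big)_{a\in\oQ}\cdot x .
\]

\begin{lemma}\label{Lem:Act}
Let $x\in X_{[c]}\cap X_\tau$.
\begin{enumerate}
\item The map $\psi_x$ takes values in $X_{[c]}$, and $\mu(\tau)\circ\psi_x$ takes values in a single $G$-orbit.
\item We have $\psi_x(1)=x$, and $\psi_{g\cdot x}=g\cdot\psi_x$ for $g\in G$. For $j\in U_x$ we have $\psi_{\psi_x(j)}(j')=\psi_x(jj')$ whenever both sides are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $T_a$ do not change the matrices $A_b$. So at $x'=\psi_x(j)$, the matrices attached to the vertex $s$ are the $A_i^\xi$, where $\xi=\xi_s$. Thus $\Phi^{(i)}(x')$ is the operator $\Phi^{(i)}(x)\otimes1$ on $E_i\otimes\xi$.

Since $\rho$ is finite, $\xi$ is trivial above a neighbourhood of $z=\tau$. So $\Phi_s(z)$ at $x'$ is conjugate to $\Phi_s(z)$ at $x$ by a matrix which is regular and invertible near $\tau$. The same then holds for $\mu_s(z)$. This proves (1).

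It also shows that the $\cR$-module $E_i$ at $x'$ is $E_i\otimes\xi$. By associativity of the tensor product, $u_a(x',\xi')\,u_a(x,\xi)=u_a(x,\xi\xi')$. Moreover, $u_a(x,\xi)$ intertwines $p(-A_a)$ and $p(-A_a^\xi)$ for $p\in T_a$. This gives the last claim of (2). The other two claims hold by construction.
\end{proof}

\begin{lemma}\label{Lem:Flow}
Assume that $X_{[c]}\subset X_\tau$, and let $f$ be a component of $\HH$. There exists $v\in\Lie J$ such that, for every $x\in X_{[c]}$, the vector $d\psi_x(v)$ is the $\pi_\tau$-Hamiltonian vector of $f$ at $x$, modulo the tangent space to $G\cdot x$.
\end{lemma}

\begin{proof}
By interpolation in $z$, the function $f$ is a polynomial in the functions $\tr A_a^k$ and $\frac1k\tr\Phi_s(w)^k$. Here $w$ runs over a finite set of nonzero numbers with $X_{[c]}\subset X_w$. All these functions are constant on $X_{[c]}$, so it suffices to treat each of them. For $\tr A_a^k$, Proposition \ref{Pr:Known}(2) provides $v\in\Lie T_a$.

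Let $f=\frac1k\tr\Phi_s(w)^k$. We have $\pi_\tau=\frac{w-\tau}{w}\pi_0+\frac\tau w\pi_w$. By Proposition \ref{Pr:Known}(1), it is enough to consider $\pi_0$. Put $R_i=\Phi^{(i)}(w)^k$. Using $\gamma_i(w)R_i=R_{i-1}\gamma_i(w)$, we find
\[
df=\sum_{i=1}^m\tr\big(d\gamma_i(w)\,\gamma_i(w)^{-1}R_{i-1}\big)
=w\sum_{i=1}^m\tr\big(\epsilon(a_i)\,dA_i\;g_i(w)^{-1}R_{i''}\big).
\]
Since $(\epsilon(a)A_a)_a$ is the moment map of $\wG$ for $\pi_0$, the Hamiltonian vector of $f$ is generated by
\begin{equation}\label{Eq:grad}
\pm w\,\big(g_i(w)^{-1}R_{i''}\big)_{1\leq i\leq m}\in\Lie\wG .
\end{equation}

Put $\kappa=z/(z-w)=1/(1-w\zeta)$, and work over $\C[\varepsilon]/(\varepsilon^2)$. As $\delta(w)\neq0$, there is a section $\phi$ of $\cR$ near $w$ which acts on each $E_i$ as $\Phi^{(i)}$. Let $\xi$ be the invertible fractional ideal which is generated by $1-\varepsilon\kappa\phi^k$ near $w$, and by $1$ elsewhere. Since $w\notin D$, it is trivialized along $\rho^{-1}(D)$. So it defines an element of $\Lie J_s$, which does not depend on $x$.

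The global sections of $E_i\otimes\xi$ are spanned by the columns of $1-\varepsilon\kappa R_i$, and $\kappa$ vanishes at $z=0$. So, away from $w$, our identification of $E_i\otimes\xi$ with $\cO^N_{\PP^1}$ is the matrix $1+\varepsilon\kappa R_i$. On the module \eqref{Eq:coker}, $\kappa$ acts as $(1+wA_i)^{-1}$. Therefore
\[
u_{a_i}(x,\xi)=1+\varepsilon\,g_i(w)^{-1}R_{i''}.
\]
We conclude by comparing with \eqref{Eq:grad}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main2}}
By Theorem \ref{Thm:Main1} and generic smoothness, $\HH|_L$ has rank $r$ at every point of the fibre over a general $c$. Let $Y$ be a connected component of this fibre. It is smooth, and the Hamiltonian vector fields span its tangent bundle.

For $y\in Y$, choose a lift $x\in X_\tau^\theta$. Shrink $U_x$ so that $\psi_x$ takes values in the open set $X_\tau^\theta$. By Lemma \ref{Lem:Act}, $\psi_x$ induces a rational map $\psi_y:J\dashrightarrow Y$ which does not depend on the lift. It is regular on $U_x$, and
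\begin{equation}\label{Eq:shift}
\psi_y(1)=y,\qquad \psi_{\psi_y(j)}=\psi_y(j\,\cdot\,)\quad\text{for }j\in U_x .
\end{equation}
By Lemma \ref{Lem:Flow} and \eqref{Eq:shift}, each Hamiltonian vector field is the image under $\psi_y$ of an invariant vector field of $J$. In particular $\psi_y$ is smooth on $U_x$, and $\psi_y(U_x)$ is open in $Y$.

Fix $y_0\in Y$. Let $J_0\subset J$ be the closed subgroup of those $j$ for which $\psi_{y_0}(j\,\cdot\,)=\psi_{y_0}$ as rational maps. Since $Y$ is irreducible, the open images of $\psi_y$ and $\psi_{y_0}$ meet. So \eqref{Eq:shift} gives $\psi_y=\psi_{y_0}(j\,\cdot\,)$ for some $j\in J$. The class $\iota(y)\in J/J_0$ of $j$ is well defined.

The map $\iota:Y\to J/J_0$ is injective, because $y=\psi_y(1)$. It satisfies
\[
\iota(\psi_y(j'))=\iota(y)\,j'\qquad\text{for }j'\in U_x.
\]
The smooth maps $\psi_y$ cover $Y$, so $\iota$ is a morphism by descent, and it is dominant. By Zariski's main theorem it is an open immersion. The last identity shows that it carries the Hamiltonian vector fields to invariant vector fields.
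\qed

\section{Applications}\label{Sec:Appl}

\subsection{Singular quiver varieties}
Let $\cM_\tau(\bn)=\Spec\C[X_\tau]^G$. The affine additive and multiplicative quiver varieties are unions of symplectic leaves of $\cM_0(\bn)$ and $\cM_1(\bn)$, respectively.

\begin{corollary}\label{Cor:Sing}
The system $\HH$ is completely integrable on every symplectic leaf of $\cM_\tau(\bn)$, and all its nonempty fibres on the leaf are Lagrangian. Each fibre of $\HH$ meets only finitely many leaves.
\end{corollary}

\begin{proof}
The points of $\cM_\tau(\bn)$ are the semisimple representations $\bigoplus_iV_i^{\oplus m_i}$, with $V_i$ simple and pairwise non-isomorphic. Fixing the multiplicities $m_i$ and the dimension vectors $\bn_i$ of the $V_i$ defines finitely many smooth strata. By \cite{Lu,LBP}, the direct sum map is an \'etale covering of such a stratum by an open subset $U$ of the product of the moduli spaces of simple representations of dimensions $\bn_i$.

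Traces generate $\C[X]^G$, and they are additive under direct sums. So \eqref{Eq:trace} shows that the covering is a Poisson map, provided that the bracket of the $i$-th factor is divided by $m_i$. Each symplectic leaf is thus covered by a set $U\cap\prod_iL_i$, where $L_i$ is a component of some $\cM_\tau^0(\bn_i,\OO_i)$.

The polynomials $\delta_a$ and $\chi_s$ are multiplicative under direct sums. They are normalized by $\delta_a(0)=1$ and $\chi_s(0,y)=(y-1)^{n_s}$. By unique factorization, the value of $\HH$ on the direct sum leaves finitely many possibilities for its values on the $V_i$. The preimage of a fibre in $U\cap\prod_iL_i$ is therefore a finite union of open subsets of products of fibres. It is Lagrangian by Theorem \ref{Thm:Main1}.

Finally, the value of $\HH$ on $V_i$ determines the characteristic polynomials of the $\mu_s(\tau)$. This leaves finitely many orbits $\OO_i$.
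\end{proof}

\subsection{Going back to the path algebra}
Completeness for all $\bn$ has a consequence which does not mention representations.

\begin{corollary}\label{Cor:NC}
The centralizer of $\cH$ in $(\cA_\sharp,\{-,-\}_\tau)$ is abelian and does not depend on $\tau$. Hence it is the only maximal abelian Lie subalgebra containing $\cH$.
\end{corollary}

\begin{proof}
Fix $\bn$. Consider the dense open subset of $\cM_\tau(\bn)$ formed by the smooth points at which the Poisson structure and $d\HH$ have maximal rank. By Corollary \ref{Cor:Sing}, $\ker d\HH$ is there a Lagrangian subspace of the tangent space to the leaf. So it is spanned by the Hamiltonian vectors of the components of $\HH$.

If $f$ centralizes $\cH$, it follows that $d\tr f$ lies in the span of the differentials of these components. Let $f'$ be a second such element. Proposition \ref{Pr:Comm} and \eqref{Eq:trace} give $\tr\{f,f'\}_{\tau'}=0$ for every $\tau'$. As $\bn$ is arbitrary, $\{f,f'\}_{\tau'}=0$. This applies in particular to $f'\in\cH$, and both claims follow.
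\end{proof}

\subsection{Character varieties}
Fix $g,l\geq0$ and conjugacy classes $\mathcal C_1,\dots,\mathcal C_l\subset\Gl_N$. Let $\mathcal X$ be the moduli space of irreducible solutions of
\begin{equation}\label{Eq:surf}
\prod_{i=1}^gX_iY_iX_i^{-1}Y_i^{-1}\prod_{j=1}^lZ_j=1,\qquad X_i,Y_i\in\Gl_N,\quad Z_j\in\mathcal C_j,
\end{equation}
with the Atiyah--Bott--Goldman symplectic form.

\begin{corollary}\label{Cor:Char}
Put
\[
\Phi(z)=\prod_{i=1}^g(1-z+zX_iY_i)(1-z+zY_iX_i)^{-1}\prod_{j=1}^l(1-z+zZ_j).
\]
The functions $\tr(X_iY_i)^k$ and the Taylor coefficients of the $\tr\Phi(z)^k$ form a completely integrable system on each component of $\mathcal X$. The conclusions of Theorems \ref{Thm:Main1} and \ref{Thm:Main2} hold for this system.
\end{corollary}

\begin{proof}
Let $Q$ have vertices $0,\dots,l$, loops $a_1,\dots,a_g$ at $0$, and arrows $b_j$ with $t(b_j)=0$ and $h(b_j)=j$. Choose an order with
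\[
a_1<a_1^*<\dots<a_g<a_g^*<b_1<\dots<b_l.
\]
Take $\bn=(N,\dots,N)$ and $\tau=1$. Define $\OO$ by the conditions $\Phi_0(1)=1$ and $\Phi_j(1)^{-1}\in\mathcal C_j$, and put $\theta\cdot\mathbf m=\sum_{j}(m_0-m_j)$.

On the open set where the $a_i$ and $b_j$ are invertible, we can normalize $b_j=1$ and put
\[
X_i=a_i,\qquad Y_i=a_i^{-1}+a_i^*,\qquad Z_j=1+b_j^*.
\]
Then $\Phi_0(z)=\Phi(z)$, and the moment map equations become \eqref{Eq:surf}. A subrepresentation of dimension $\mathbf m$ satisfies $m_j\leq m_0$. Those with $\theta\cdot\mathbf m=0$ correspond to the subspaces preserved by all the $X_i,Y_i,Z_j$. So stability is equivalent to irreducibility.

For an invertible arrow $a$, put $X=a$ and $Y=a^{-1}+a^*$. The terms of $\widetilde\omega_1$ indexed by $a$ and $a^*$ then add up to $\frac12\big((X|Y)-(Y|X)\big)$. This is the $2$-form of the double of $\Gl_N$. By \cite[\S9]{AMM}, $\mathcal X$ is thus an open symplectic subvariety of $\cM_1^\theta(\bn,\OO)$, up to the normalization of the form.

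The Hamiltonians attached to the arrows $b_j,b_j^*$ and to the vertices $j\neq0$ are constant on $\mathcal X$. We conclude by Theorems \ref{Thm:Main1} and \ref{Thm:Main2}.
\end{proof}

\subsection{Previously studied examples}
For the Jordan quiver with a framing of dimension one, the functions $\tr(aa^*)^k$ are already complete. They give the trigonometric Calogero--Moser system for $\tau=0$, and one of the Ruijsenaars--Schneider families of \cite{CF1} for $\tau=1$. For $\bn=(1,\dots,1)$, they give the torus moment map of a hypertoric variety.

For star-shaped quivers with scalar parameters, the $\tr(aa^*)^k$ are instead constant on each leaf, and all the Hamiltonians come from the central vertex. They are those of an XXX spin chain for $\tau=0$, and they are of Alekseev's type \cite{Al} for $\tau=1$. A general quiver needs both kinds of Hamiltonians, and Theorem \ref{Thm:Main1} shows that it needs no others.

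\end{document}
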